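\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{assumption}[equation]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}\def\FF{\mathbb{F}}\def\TT{\mathbb{T}}\def\AAA{\mathbb{A}}
\def\cO{\mathcal{O}}\def\cX{\mathcal{X}}\def\cY{\mathcal{Y}}\def\cU{\mathcal{U}}\def\cM{\mathcal{M}}\def\cP{\mathcal{P}}
\def\fm{\mathfrak{m}}\def\rH{\mathrm{H}}\def\sH{\mathsf{H}}\def\bT{\mathbf{T}}\def\rb{\overline{\rho}}
\def\SO{\mathrm{SO}}\def\Sp{\mathrm{Sp}}\def\Fr{\mathrm{Fr}}\def\Frob{\mathrm{Frob}}
\def\sss{\mathrm{ss}}\def\Pa{\mathrm{Pa}}\def\hs{\mathrm{hs}}\def\RG{\mathrm{R}\Gamma}\def\RP{\mathrm{R}\Psi}
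\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\loc}{loc}\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\res}{res}\DeclareMathOperator{\Cor}{Cor}

\begin{document}
\title[Level raising on orthogonal Shimura varieties]{Arithmetic level raising on orthogonal Shimura varieties and the size of Selmer groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove arithmetic level raising theorems for the Shimura varieties of $\SO(2n-1,2)$, for every $n\geq2$, at primes of good reduction as well as at ramified primes. In the good reduction case the Abel--Jacobi map from supersingular cycles is surjective. No patching is used. The two theorems yield a bipartite Euler system for Gross--Prasad motives of $\SO_{2n}\times\SO_{2n+1}$. We deduce that the length of the Selmer group is at most twice the valuation of the period. In a congruence class of multiplicity one that contains a unit period, we prove equality, together with converse theorems in ranks zero and one.
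\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Consider a newform $f$ of weight $2$ with irreducible residual representation, and a prime $p$ with $a_p\equiv p+1$. Two geometric theorems lie behind the resulting congruence. At a prime where a Shimura curve is ramified, the singular part of its local Galois cohomology is a space of functions on a Shimura set. At a prime of good reduction, supersingular divisors generate the unramified part; this is Ribet's geometric form of Ihara's lemma. Bertolini and Darmon \cite{BD} turned the two theorems into two reciprocity laws. The first shows that a Selmer group is finite. Both together control its order \cite{How}, and they enter into the converse to the theorem of Gross--Zagier and Kolyvagin in \cite{Zha}.

In higher rank, the results closest to ours are the following.
\begin{itemize}
\item For unitary groups, the ramified theorem is proved in \cite{LTXZZ} and the good reduction theorem in \cite{LTX}, under hypotheses coming from Taylor--Wiles patching. See also \cite{LT} for Hilbert modular varieties, and \cite{Yan} for Ihara's lemma on definite unitary groups.
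\item Wang \cite{Wan} proves the ramified theorem for $\mathrm{GSp}_4$ and rigid residual representations, with the motives of $\SO_4\times\SO_5$ in view. That article is our starting point.
\item Sweeting \cite{Swe} bounds ranks of Selmer groups for the spin motive of $\mathrm{GSp}_4$, using reciprocity inequalities with a bounded error.
\item Peng and Whitmore \cite{PW} prove an $R=\TT$ theorem for rigid self-dual representations. They announce applications to the Beilinson--Bloch--Kato conjecture in the orthogonal Gross--Prasad setting, in Peng's thesis.
\end{itemize}
As far as we know, the good reduction theorem was not available for Siegel threefolds. We prove both theorems for odd orthogonal groups of every rank, and apply them to the order of Selmer groups.

\subsection{Main results}
Fix $n\geq2$ and a prime $\ell>4n+2$, and put $d=2n-1$. Let $\cO$ be the ring of integers of a finite extension $E/\QQ_\ell$, with uniformizer $\lambda$ and residue field $k$. A representation $\rb:G_\QQ\to\mathrm{GL}_{2n}(k)$ is \emph{big symplectic} if it has cyclotomic multiplier and its image lies between $\Sp_{2n}(k_0)$ and $\mathrm{GSp}_{2n}(k_0)$ for a subfield $k_0\subset k$. It is \emph{big orthogonal} if its image lies between the split groups $\Omega_{2n}(k_0)$ and $\mathrm{O}_{2n}(k_0)$.

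\begin{definition}\label{lr}
Let $\rb$ be big symplectic and unramified at $p\neq\ell$. We call $p$ a \emph{level raising prime} if $1$ is a simple eigenvalue of $\rb(\Frob_p)$ and $-1$ is not an eigenvalue.
\end{definition}
Then $p^{-1}$ is another simple eigenvalue, and $p\not\equiv\pm1\pmod\ell$.

Let $X$ be the Shimura variety of a quadratic space over $\QQ$ of signature $(d,2)$. Its level is neat, arbitrary at a finite set $\Sigma\ni2,\ell$, and hyperspecial or paramodular elsewhere (\S\ref{levels}). Let $\rb$ be big symplectic and unramified outside $\Sigma$. Let $\fm$ be its maximal ideal in the Hecke algebra, and put $\sH=\rH^d(X_{\overline\QQ},\cO(n))_\fm$. For a level raising prime $p\notin\Sigma$, let $Z_\hs$ and $Z_\Pa$ denote Shimura sets of the definite space obtained by changing the invariants at $p$ and $\infty$, with hyperspecial and paramodular level at $p$.

\begin{theorem}[Arithmetic level raising]\label{A}\leavevmode
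\begin{enumerate}
\item Suppose that $X$ has hyperspecial level at $p$. The Abel--Jacobi map on the components of the supersingular locus,
\[\cO[Z_\Pa]_\fm\longrightarrow\rH^1(\FF_p,\sH),\]
is surjective.
\item Suppose that the group is non-split at $p$ and that $X$ has paramodular level there. With $P_p$ the Hecke polynomial, there is an isomorphism
\[\rH^1_{\mathrm{sing}}(\QQ_p,\sH)\cong\cO[Z_\hs]_\fm/P_p(1).\]
\end{enumerate}
\end{theorem}
Part (1) is an integral Tate conjecture over $\FF_p$ in codimension $n$, localized at $\fm$. For $n=2$, part (2) is the isomorphism of \cite{Wan}, without rigidity. Theorems \ref{ram} and \ref{good} also identify the Hecke eigenspaces modulo $\lambda^m$ on the two sides.

We turn to Selmer groups. Let $V=V^\flat\oplus\QQ x$ be positive definite of dimension $2n+1$, and suppose that the discriminant character $\eta$ of $V^\flat$ is non-trivial. Fix neat levels $K^\flat\subset K$. At $\ell$ and outside $\Sigma$, we require them to be the stabilizers of self-dual lattices $L_v^\flat$ and $L^\flat_v\oplus\ZZ_vx$. Let $\rb$ be as above, and let $\rb'$ be big orthogonal, unramified outside $\Sigma$, with determinant $\eta$ and maximal ideal $\fm'$. A level raising prime $p\notin\Sigma$ is \emph{admissible} if $\eta(p)=-1$ and $1$ is a simple eigenvalue of $(\rb\otimes\rb')(\Frob_p)$.

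\begin{assumption}\label{hyp}
There is an admissible prime, and $\rH^0(\QQ_v,\rb\otimes\rb')=0$ for $v\in\Sigma\smallsetminus\{\ell\}$.
\end{assumption}

For a finite set $S$ of admissible primes, change the invariant of $V^\flat$ at the primes of $S$, and also at $\infty$ if $|S|$ is odd. This gives $V_S=V_S^\flat\oplus\QQ x$. At $p\in S$ we use hyperspecial level on $V_S^\flat$ and paramodular level on $V_S$. We obtain a map of Shimura sets $\iota:Z^\flat_S\to Z_S$ if $|S|$ is even, and of Shimura varieties $\iota:Y_S\to X_S$ if $|S|$ is odd.

Let $(\varphi,\varphi')$ be a pair of eigenforms of level $S$ that lifts $(\rb,\rb')$, normalized to be non-zero modulo $\lambda$, with Galois representations $T,T'$ (Definition \ref{pair}). Put $\bT=T\otimes T'$, and let $\Sel=\rH^1_f(\QQ,\bT\otimes E/\cO)$ be the Bloch--Kato Selmer group. For even $|S|$ we have the period
\[\cP(\varphi,\varphi')=\sum_{z\in Z_S^\flat}\varphi(\iota z)\varphi'(z).\]
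For odd $|S|$, the graph of $\iota$ gives a class $\kappa(\varphi,\varphi')\in\rH^1_f(\QQ,\bT)$, whose index of divisibility we denote by $\ord_\lambda\kappa$.

Call $(\rb,\rb')$ \emph{primitive} if, for some $S$ of even cardinality, the eigenspaces $k[Z_S][\fm]$ and $k[Z_S^\flat][\fm']$ are lines on which the period is non-zero.

\begin{theorem}\label{B}
Under Assumption \ref{hyp}, the following hold for every $S$ and every such pair $(\varphi,\varphi')$.
\begin{enumerate}
\item If $|S|$ is even and $\cP(\varphi,\varphi')\neq0$, then $\Sel$ is finite and
\[\len\Sel\leq2\ord_\lambda\cP(\varphi,\varphi').\]
\item If $|S|$ is odd and $\kappa(\varphi,\varphi')\neq0$, then $\Sel$ has corank one and
\[\len(\Sel/\Sel_{\mathrm{div}})\leq2\ord_\lambda\kappa(\varphi,\varphi').\]
\item If $(\rb,\rb')$ is primitive, both inequalities are equalities, and both converses hold: finiteness of $\Sel$ implies $\cP(\varphi,\varphi')\neq0$ in the even case, and corank one implies $\kappa(\varphi,\varphi')\neq0$ in the odd case.
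\end{enumerate}
\end{theorem}

The proofs take place on the complement $U$ of the supersingular locus. There Hecke correspondences at $p$ are finite, so identities between them can be checked at ordinary points. In the ramified case, Frobenius satisfies on $U$ a proper factor of the Hecke polynomial, which does not vanish at $1$. In the good reduction case, the level raising operator factors on $U$ as $\Theta_2(1-pF)$, and this makes it injective on one eigenspace of Frobenius. Its kernel is a global Galois module, so it vanishes, as in Mazur's principle.

\subsection{Applications and prospects}
The Ichino--Ikeda conjecture expresses $\cP^2$ as a central value of the Rankin--Selberg $L$-function. Thus Theorem \ref{B}(3) is the $\lambda$-part of the Bloch--Kato formula, written in terms of periods. In the odd case it also shows that a Selmer group of rank one is spanned over $E$ by an algebraic cycle. Suppose that one pair of eigenforms in characteristic zero, each of multiplicity one, has non-zero period. Then it is primitive for almost all $\lambda$, and for those $\lambda$ satisfying our hypotheses, part (3) applies to all its level raisings.

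We do not prove primitivity in general, and we do not relate periods to $L$-values. We treat only trivial coefficients over $\QQ$. The condition $\eta\neq1$ is essential to the method, so for $n=2$ the orthogonal factor is of Asai type.

\subsection{Notations and conventions}
\begin{itemize}
\item The ring $\Lambda$ is $\cO/\lambda^m$ or $\cO$, and $\Lambda[Z]$ is the module of functions on a finite set $Z$.
\item Frobenius elements are geometric, and $F$ is a fixed one at $p$. For $c\in\cO^\times$, we write $M^{(c)}$ for the summand of $M$ on which $F-c$ is topologically nilpotent.
\item Cohomology is geometric unless a base field is shown. On a Shimura variety of dimension $e$, and on subschemes of its model, the omitted coefficients are $\Lambda(\lceil e/2\rceil)$.
\end{itemize}

\section{Orthogonal Shimura varieties}
\subsection{Levels and Hecke polynomials}\label{levels}
Let $W$ be a quadratic space over $\QQ$ of dimension $2n$ or $2n+1$, and put $G=\SO(W)$. When working at $v\notin\Sigma$ in odd dimension, we scale the form to have unit discriminant at $v$. A lattice $L$ is \emph{hyperspecial} if $L=L^\vee$ or $L=vL^\vee$.

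In odd dimension, a lattice $N$ is \emph{paramodular} if $vN^\vee\subset N\subset N^\vee$ and $\dim N^\vee/N=2n$. The paramodular group consists of the elements of $\SO(N)$ of determinant one on $N^\vee/N$. The other coset defines an involution $w$. If $G_v$ is split, the self-dual lattices containing $N$ correspond to the Lagrangians of $N^\vee/N$. They form two families, and the paramodular group is the stabilizer of a pair $(N,o)$, with $o$ a family.

For hyperspecial or paramodular $K_v$, the Hecke polynomial $P_v(t)$ is monic of degree $2n$, with coefficients in the centre of the Hecke algebra. On an unramified principal series, its roots are the eigenvalues of the Satake parameter in the standard representation, multiplied by $v^{-1/2}$ if $\dim W$ is odd. Put $P_v^\circ=P_v$ if $G_v$ is split. Otherwise define $P_v^\circ$ by
\begin{equation}\label{factor}
P_v=(t^2-1)P_v^\circ\quad(\dim W=2n),\qquad P_v=(t-w)(t-w/v)P_v^\circ\quad(\dim W=2n+1).
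\end{equation}
Let $\TT$ be the polynomial $\cO$-algebra on the coefficients of all the $P_v$ with $v\notin\Sigma$, including the paramodular primes. It acts by self-adjoint operators. The ideal $\fm$ of $\rb$ is defined by $P_v\equiv\det(t-\rb(\Frob_v))$.

\subsection{The supersingular locus}
Let $W$ have signature $(e,2)$, let $X$ be its Shimura variety, and let $p\notin\Sigma$. Let $\cX/\ZZ_p$ be the canonical model \cite{MP16}, with special fibre $\overline X$ and supersingular locus $X^\sss$. Put $\cU=\cX\smallsetminus X^\sss$ and $U=\overline X\smallsetminus X^\sss$. Let $W'$ be the definite space with the invariants of $W$ changed at $p$ and $\infty$, and put $G'=\SO(W')$.

We recall the geometry from \cite{MP16,HP,Oki,HZ}. For (2) see also \cite{GHN,SYZ}, and for the reducedness in (4) see \cite{LZ}.

\begin{proposition}\label{geom}\leavevmode
\begin{enumerate}
\item At hyperspecial level $\cX$ is smooth. At paramodular level it is regular, and smooth outside finitely many supersingular points, which are ordinary quadratic singularities.
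\item The ordinary locus is dense. The non-basic Rapoport--Zink spaces have zero-dimensional reduced schemes.
\item We have $X^\sss=G'(\QQ)\backslash(\cM_0\sqcup\cM_1)\times G(\AAA_f^p)/K^p$. The two pieces are exchanged by Frobenius, and by the elements of $G'(\QQ_p)$ whose spinor norm has odd valuation. Components and singular points in each $\cM_i$ are indexed by lattices in $W'_p$, as follows, and Frobenius preserves the indexing lattice.
\[
\begin{array}{c|c|c|c|c|c|c}
&\dim W&G_p&K_p&\dim X^\sss&\text{components}&\text{singular points}\\\hline
\mathrm{(E_0)}&2n&\text{split}&\hs&n-2&&\\
\mathrm{(E)}&2n&\text{non-split}&\hs&n-1&\hs&\\
\mathrm{(G)}&2n+1&\text{split}&\hs&n-1&\Pa&\\
\mathrm{(P)}&2n+1&\text{split}&\Pa&n-1&&\Pa\\
\mathrm{(R)}&2n+1&\text{non-split}&\Pa&n&\hs&\Pa
\end{array}
\]
\item In case (R), the component $S_L$ is smooth, and its open stratum is a Coxeter Deligne--Lusztig variety of type ${}^2D_{n+1}$. It contains the singular point $N$ if and only if $N\subset L$. If $L,L'\supset N$, the scheme $S_L\cap S_{L'}$ is smooth of dimension $n-\dim(L/L\cap L')$.
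\end{enumerate}
\end{proposition}

By \cite{LS}, nearby cycles compute both $\rH^*(X)$ and $\rH_c^*(X)$. Hence there is an exact sequence
\begin{equation}\label{les}
\cdots\to\rH^i_c(U)\to\rH^i_c(X)\to\rH^i(X^\sss,\RP)\to\rH_c^{i+1}(U)\to\cdots.
\end{equation}

\subsection{Vanishing cycles}
At paramodular level put $\Phi=\bigoplus_\sigma\mathrm{R}^d\Psi_\sigma$ and $\Phi^*=\bigoplus_\sigma\rH^d_\sigma(\overline X,\RP)$, where $\sigma$ runs through the singular points. There are mutually dual maps $a:\rH_c^d(X)\to\Phi$ and $a^*:\Phi^*\to\rH^d(X)$. Inertia acts trivially on $\Phi$, and $\Phi^*=\Phi(1)$. By the Picard--Lefschetz formula, the monodromy operator is $\mathrm N=\pm a^*a$; see \cite[XV]{SGA} or \cite[\S5]{Wan}.

For the split odd group, define Hecke operators from hyperspecial to paramodular level by
\[\theta f(N,o)=\sum_{L\in o}f(L),\qquad\Theta^\pm=(1\pm w)\theta,\qquad\Theta=\Theta^-.\]
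We denote transposes by $\vee$.

\begin{lemma}\label{van}\leavevmode
\begin{enumerate}
\item In case (P), we have $\rH^d(X^\sss,\RP)=\Phi\cong\Lambda[Z_\Pa]$, and $F^2=1$ on this module.
\item In case (R), there is an exact sequence
\[\rH^d(X^\sss)\to\rH^d(X^\sss,\RP)\to\Phi\xrightarrow{\alpha}\rH^{2n}(X^\sss)\to\rH^{2n}(X^\sss,\RP).\]
We have $F^2=1$ on the source and target of $\alpha$. On $F$-invariants, $\alpha$ is $\pm\theta^\vee:\Lambda[Z_\Pa]^{w=-1}\to\Lambda[Z_\hs]$. On $\rH^d(X^\sss,E(n))$ we have $F^2=p^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sequence comes from the triangle of vanishing cycles, and in case (P) the groups $\rH^d(X^\sss)$ and $\rH^{2n}(X^\sss)$ vanish. A generator of $\mathrm{R}^d\Psi_\sigma$ is the difference of the two rulings of the projectivized tangent cone. At the point $N$ the tangent space is $N^\vee/N$ tensored with a line, so the paramodular group preserves each ruling. Thus $\Phi\cong\Lambda[Z_\Pa]$. Frobenius commutes with $G'(\QQ_p)$ and preserves $N$, so it acts by $\pm w$.

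In case (R), $\alpha$ is computed on the blow-up, by intersecting the difference of the rulings with the projectivized tangent space of $S_L$ \cite[\S5.4]{Wan}. This is a maximal linear subspace of the quadric, so the result is $\pm1$ according to its ruling. By Proposition \ref{geom}(4), the rulings correspond to the two families of lattices. This identifies $\alpha$.

Finally, $\rH^{2n-1}(X^\sss)$ is a quotient of the group $\rH_c^{2n-1}$ of the open strata. By \cite[(7.3)]{Lus}, the square of Frobenius acts on the latter by $p^{2n-2}$ before twisting.
\end{proof}

\subsection{Hecke operators at $p$}\label{cor}
Let $X\leftarrow X''\to X'$ be a Hecke correspondence between levels of the above kinds. The normalization of $\cX\times\cX'$ in $X''$ carries an isogeny of Kuga--Satake abelian schemes. It is proper over both factors, by the extension property. Away from the supersingular locus it is finite over both, by Proposition \ref{geom}(2).

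The correspondence therefore specializes to an element of $\Cor(U,U')$, the free $\cO$-module on the integral subschemes of $U\times U'$ of dimension $e$ that are finite over both factors. Such cycles can be composed and transposed. They act on $\rH_c^*$ by pull-back and trace, and they are determined by their values at general closed points. The map $\rH^*_c(U)\to\rH_c^*(X)$ respects Hecke operators, cup products and traces.

\begin{proposition}\label{FS}
The sequence \eqref{les} is $\TT$-equivariant. So are the maps in Lemma \ref{van}, and the identifications of the top cohomology of $X^\sss$ with functions on Shimura sets in cases (E), (G), (R). Here $\TT$ acts on a Shimura set through the Hecke polynomials of $G'$, including the one at $p$.
\end{proposition}
\begin{proof}
Only $P_p$ requires an argument, and we follow the method of \cite{Kos}. The sequence \eqref{les} is attached to the tube of $U$ in the good reduction locus. This tube is stable under Hecke correspondences, so the sequence is equivariant.

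Let $\mathcal A$ be the smooth $G'(\QQ_p)$-module of functions on $G'(\QQ)\backslash G'(\AAA_f)/K^p$. For an equivariant constructible complex $\mathcal F$ on $\cM=\cM_0\sqcup\cM_1$, with Verdier dual $\mathbb D\mathcal F$, uniformization gives
\[\RG(X^\sss,\mathcal F)=\mathrm{RHom}_{G'(\QQ_p)}(\RG_c(\cM,\mathbb D\mathcal F),\mathcal A).\]
The Bernstein centre of $G'(\QQ_p)$ acts on this through $\mathcal A$, functorially in $\mathcal F$. For $\mathcal F=\RP$, the first argument is, up to shift and twist, the compactly supported cohomology of the basic local Shimura variety \cite{PR}.

That complex is the restriction to the basic stratum of a Hecke functor applied to $\text{c-Ind}_{K_p}^{G(\QQ_p)}\Lambda$ \cite[IX.3]{FS}. Excursion operators commute with Hecke functors \cite[IX.5]{FS}. Their actions on it through $G$ and through $G'$ therefore agree. Apply this to the coefficients of the characteristic polynomial of Frobenius in the standard representation, which is self-dual. Excursion operators are compatible with parabolic induction, and give the usual parameters for tori and for characters of a quaternion algebra \cite[IX.6, IX.7]{FS}. So on compact inductions from parahoric subgroups of either group, these operators give $P_p$, after our normalization. This last identity can be checked in characteristic zero, since the Hecke algebras are torsion free.
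\end{proof}

\section{The level raising operator}
\subsection{A congruence relation}
Let $y$ be an ordinary point of $\overline X$, and choose a lift $\tilde y$ at infinite level in characteristic zero. The connected-\'etale sequence singles out an isotropic line in $W_p$. Let $R$ be the unipotent radical of its stabilizer. Let $\mu$ be a cocharacter of that stabilizer with weight $1$ on the line and weight $0$ on the middle graded piece.

\begin{lemma}\label{ordinary}
The reduction of the translate $\tilde yg$ depends only on the class of $g$ in $R\backslash G(\QQ_p)/K_p$. Replacing $g$ by $\mu(p)^{-1}g$ applies the Frobenius morphism $\Fr$ to it.
\end{lemma}
\begin{proof}
This is the usual description of ordinary isogenies; compare \cite{Wed}. The Kuga--Satake $p$-divisible group at $y$ is the product of its multiplicative and \'etale parts. So the reduction of an isogeny depends only on the graded Tate lattice, on which $R$ acts trivially. The element $\mu(p)^{-1}$ enlarges the multiplicative part by $p^{-1}$, which amounts to dividing by the kernel of Frobenius. The quasi-isogeny transports the tensors, and these determine the point \cite[Corollary 1.3.11]{Kis}. At paramodular level, apply this to the smooth model of one dimension more, over which $\cX$ classifies a special endomorphism \cite{MP16}.
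\end{proof}

We now also write $F$ for the correspondence $p^{-\lceil e/2\rceil}\Fr$.

\begin{proposition}\label{ES}
We have $P_p^\circ(F)=0$ in $\Cor(U,U)$. If $K_p$ is hyperspecial, then $P_p(F)$ kills $\rH^e_c(X)$.
\end{proposition}
\begin{proof}
On compactly supported functions on $R\backslash G(\QQ_p)/K_p$, the centre of the Hecke algebra acts through its constant term along $R$. The constant term of $P_p^\circ$ has the root $p^{-\lceil e/2\rceil}\mu(p)^{-1}$, coming from the factor $\mathbb G_m$ of the Levi subgroup. Indeed, the roots removed in \eqref{factor} come from the anisotropic kernel. Lemma \ref{ordinary} and the density of the ordinary locus give the first claim.

For the second, use \eqref{les}. The group $\rH^e(X^\sss)$ is zero in cases ($\mathrm E_0$) and (G), and it is killed by $F^2-1$ in case (E).
\end{proof}

\subsection{Factoring the level raising operator}
Suppose now that $\dim W=2n+1$ and that $G_p$ is split. An isotropic line in $W_p$ gives an isotropic line $\bar l$ in $N^\vee/N$. Every Lagrangian that does not contain $\bar l$ meets in a hyperplane exactly one Lagrangian that contains $\bar l$. The two lie in opposite families, and each Lagrangian containing $\bar l$ arises $p^{n-1}$ times. Writing $[L]$ for the $R$-orbit of $L$, we get
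\begin{equation}\label{count}
\sum_{L\in o}[L]=\sum_{L\in o,\ \bar l\subset L/N}[L]+p^{n-1}\sum_{L\notin o,\ \bar l\subset L/N}[\mu(p)L].
\end{equation}

\begin{lemma}\label{gram}
Put $c=2p^{n(n+1)/2}$. Then $\Theta^{\pm\vee}\Theta^\pm=cP_p(\mp1)$. The same formula holds for $\Theta^\pm\Theta^{\pm\vee}$ on the part where $w=\pm1$.
\end{lemma}
\begin{proof}
It suffices to check this on a unitary unramified principal series, with parameters $\alpha_1,\dots,\alpha_n$. A Borel subgroup has two orbits on the pairs $(N,o)$, and $w$ exchanges them. So each eigenspace of $w$ on the paramodular vectors is a line. Iterating \eqref{count} along a maximal isotropic flag shows that $\Theta^\pm$ sends the spherical vector to $\prod_i(1\pm p^{1/2}\alpha_i)$ times a generator of that line. The norm of this generator depends neither on the $\alpha_i$ nor on the sign. Both composites therefore equal
\[c'\prod_i(1\pm p^{1/2}\alpha_i)(1\pm p^{1/2}\alpha_i^{-1})=c'p^nP_p(\mp1)\]
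for one constant $c'$. On constant functions, counting lattices gives $\Theta^{+\vee}\Theta^+=2\prod_{i=1}^n(p^i+1)(p^{i-1}+1)$. Hence $c'=2p^{n(n-1)/2}$.
\end{proof}

Let $X$ have hyperspecial level at $p$. Let $X_\Pa$ be the corresponding variety of paramodular level, and $U_\Pa$ its non-supersingular locus.

\begin{proposition}\label{key}
There is a $\TT$-equivariant correspondence $\Theta_2$ between $U$ and $U_\Pa$, defined over $\FF_p$, such that
\[\Theta=\Theta_2(1-pF).\]
There is also $Q\in\TT[F^{\pm1}]$, non-zero modulo $(\fm,F-1)$ if $p$ is a level raising prime, such that $\Theta_2^\vee\Theta_2=Q$, and $\Theta_2\Theta_2^\vee=Q$ on the part where $w=-1$.
\end{proposition}
\begin{proof}
The two sums in \eqref{count} are distinguished by the difference between the multiplicative and \'etale heights of the isogeny. This difference is locally constant on the ordinary locus. So the specialization of $\theta$ is a sum $\theta_1+\theta_2$ of two cycles defined over $\FF_p$. By Lemma \ref{ordinary} and \eqref{count}, their pull-back operators satisfy $p^{n-1}\theta_1=w\theta_2\Fr^*$, that is, $\theta_1=w\theta_2\,pF$. We take $\Theta_2=(1-w)\theta_2$.

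Up to units, $F$ permutes the integral correspondences. It multiplies the ratio of their two degrees by $p^d$, so it has no finite orbit. The modules of correspondences are thus free over $\cO[F^{\pm1}]$, and non-zero Laurent polynomials in $F$ can be cancelled. In particular $\Theta_2$ commutes with $\TT$, since $\Theta$ does.

Put $s(t)=t+(pt)^{-1}$ and write $P_p(t)=t^nB(s(t))$. We have $F^\vee=(pF)^{-1}$, so
\[\Theta^\vee\Theta=(1-F^{-1})(1-pF)\,\Theta_2^\vee\Theta_2=p\,(s(1)-s(F))\,\Theta_2^\vee\Theta_2.\]
By Lemma \ref{gram} and Proposition \ref{ES}, the left side is $c\,(B(s(1))-B(s(F)))$. Cancelling gives
\[Q=\frac cp\cdot\frac{B(s(1))-B(s(F))}{s(1)-s(F)}.\]
The other composite is treated in the same way. Modulo $(\fm,F-1)$, the element $Q$ is a unit times $B'(s(1))$. This is non-zero, because $1$ is a simple root of $P_p$.
\end{proof}

\section{Galois modules with big image}
Let $\rb$ be big symplectic or big orthogonal. The following lemma is a variant of the theorem of Boston--Lenstra--Ribet \cite{BLR}.

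\begin{lemma}\label{typic}\leavevmode
\begin{enumerate}
\item Let $r$ be an irreducible representation of $G_\QQ$ over $\overline k$. If the eigenvalues of every $r(g)$ are eigenvalues of $\rb(g)$, then $r\cong\rb$.
\item Let $T$ be a lift of $\rb$ to $\Lambda=\cO/\lambda^m$. Let $M$ be a finite $\Lambda[G_\QQ]$-module on which every $g$ satisfies its characteristic polynomial on $T$. Then $M=T\otimes\Hom_{G_\QQ}(T,M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The kernel of $\rb$ acts unipotently, hence trivially. Let $\Gamma_0$ be $\Sp_{2n}(k_0)$ or $\Omega_{2n}(k_0)$, and put $q=|k_0|$. A constituent of $r|_{\Gamma_0}$ has a $q$-restricted highest weight $\nu$. Evaluating on coroots shows that all its weights pair with all coroots to $0$ or $\pm1$ modulo $q-1$.

For a simple root $\beta$, the number $b=\langle\nu,\beta^\vee\rangle$ is therefore $0$, $1$, $q-2$ or $q-1$. In the last two cases $\nu-\beta$ is a weight, and $b-2$ violates the congruence. By induction on the height, $\nu$ pairs to $0$ or $1$ with every positive coroot. The trivial representation is excluded by an element without the eigenvalue $1$, and the half-spin representations do not factor through $\Gamma_0$. So the constituent is the standard representation, and $r=\rb\otimes r_0$ with $r_0$ trivial on $\Gamma_0$.

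Multiplication by an eigenvalue of $r_0(g)$ preserves the set of eigenvalues of every element of the coset $\rb(g)\Gamma_0$. This coset contains elements with eigenvalue set $\{t,u/t\}$ ($u$ fixed), or $\{1,t^{\pm1}\}$, or $\{\pm1,t^{\pm1}\}$, where $t$ runs through a coset of the squares in $k_0^\times$. Only $1$ preserves all these sets. Thus $r_0$ is trivial.

(2) By (1), the image of $\Lambda[G_\QQ]$ in $\End(M)$ is $\mathrm M_{2n}(A)$, for a finite local $\Lambda$-algebra $A$ with residue field $k$, not assumed commutative. By Morita equivalence, it suffices to show that the resulting representation over $A$ is conjugate to $T\otimes A$. By induction on the length of $A$, we may assume that they differ by a cocycle $\gamma$ with values in $\End(\rb)$.

Choose $g$ such that $\rb(g)\in\Gamma_0$ has distinct eigenvalues. The characteristic equation forces $\gamma(g)$ to have zero diagonal in an eigenbasis. The same holds for $\gamma(hg)$ with $h\in\ker\rb$, and hence for $\gamma(h)$. So $\gamma(\ker\rb)$ spans a submodule of $\End(\rb)$ with no $g$-invariants. Every constituent of $\End(\rb)$ has the weight zero, so this submodule vanishes. Finally $\rH^1(\operatorname{im}\rb,\End(\rb))=0$, since $\ell>4n+2$ \cite{GHTT}.
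\end{proof}

Take $\rb$ symplectic if $\dim W$ is odd, and orthogonal otherwise.

\begin{proposition}\label{vanish}
We have $\rH^i_c(X)_\fm=\rH^i(X)_\fm$, and these groups vanish for $i\neq e$. The module $\sH_\Lambda=\rH^e(X)_\fm$ is free over $\Lambda$ and self-dual, and all its irreducible Galois subquotients are isomorphic to $\rb$. The same holds if finitely many primes are omitted from $\TT$.
\end{proposition}
\begin{proof}
A Levi subgroup of a proper rational parabolic subgroup has a factor $\mathrm{GL}_1$ or $\mathrm{GL}_2$. So for an eigensystem in the cohomology of the Borel--Serre boundary, the $P_v$ are divisible by the characteristic polynomials of a Galois representation of dimension at most two. By Lemma \ref{typic}(1), $\fm$ does not occur in the boundary.

Yang and Zhu \cite{YZ} prove the following for Shimura varieties of abelian type and $\ell$ greater than the Coxeter number. After localization at a generic Satake parameter at an odd hyperspecial prime $v$, the group $\rH^i(X,k)$ vanishes for $i<e$ and $\rH^i_c(X,k)$ vanishes for $i>e$. For split $G_v$, generic means that no root of the dual group takes the value $v$ on the parameter. Since $\Gamma_0$ is perfect, we can choose a split $v\equiv1\pmod\ell$ with $\rb(\Frob_v)$ regular semisimple. This gives the vanishing, and hence freeness and self-duality. The assertion on subquotients follows from Proposition \ref{ES}, the Chebotarev theorem and Lemma \ref{typic}(1).
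\end{proof}

An \emph{eigensystem} over $\Lambda$ is a homomorphism $\chi:\TT\to\Lambda$ lifting $\fm$, together with a lift $T$ of $\rb$ such that $\chi(P_v)=\det(t-\Frob_v\mid T)$ for almost all $v$. Put $I=\ker\chi$. For finite $\Lambda$, Lemma \ref{typic}(2) applies to $\sH_\Lambda[I]$ and $\sH_\Lambda/I$. Hence, for a simple eigenvalue $c$ of $\rb(\Frob_p)$, evaluation on a generator of $T^{(c)}$ gives
\begin{equation}\label{morita}
\Hom_{G_\QQ}(T,\sH_\Lambda[I])\cong\sH_\Lambda[I]^{(c)}.
\end{equation}
We say that a level raising prime $p$ is \emph{level raising for $(\chi,T)$} if $T$ is unramified at $p$, and $\chi(P_p)=\det(t-\Frob_p\mid T)$ vanishes at $t=1$.

\section{Tate cycles and arithmetic level raising}
\subsection{Tate cycles in even dimension}
\begin{proposition}\label{tate}
In case (E), suppose that $1$ is a simple eigenvalue of $\rb(\Frob_p)$. Then the restriction map $\sH_\Lambda^{(1)}\to\Lambda[Z_\hs]_\fm$ and the cycle class map $\Lambda[Z_\hs]_\fm\to\sH_\Lambda^{(1)}$ are isomorphisms.
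\end{proposition}
\begin{proof}
Since $P_p^\circ(1)\notin\fm$, Proposition \ref{ES} gives $\rH_c^*(U)^{(1)}_\fm=0$. The first claim follows from \eqref{les} and Proposition \ref{FS}. The second is its dual.
\end{proof}

\subsection{The ramified case}
\begin{theorem}\label{ram}
In case (R), let $p$ be a level raising prime.
\begin{enumerate}
\item The sequence $0\to\sH_\Lambda^{(1)}\xrightarrow{a}\Lambda[Z_\Pa]_\fm^{w=-1}\xrightarrow{\theta^\vee}\Lambda[Z_\hs]_\fm\to0$ is exact.
\item We have $\rH^1_{\mathrm{sing}}(\QQ_p,\sH_\Lambda)\cong\Lambda[Z_\hs]_\fm/P_p(1)$.
\item Let $\Lambda$ be finite, let $p$ be level raising for $(\chi,T)$, and let $v_1$ generate $T^{(1)}$. The relation $a(j(v_1))=\Theta f$ defines an isomorphism $j\mapsto f$ from $\Hom_{G_\QQ}(T,\sH_\Lambda[I])$ to $\Lambda[Z_\hs][I]$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1) we may take $\Lambda=\cO$. Since $P_p(-1)\notin\fm$, formula \eqref{factor} shows that $w=1$ on $\rH_c^*(U)_\fm$. Then $P_p^\circ(1)$ is invertible there, and Proposition \ref{ES} gives $\rH_c^*(U)_\fm^{(1)}=0$. So $\rH^i(X^\sss,\RP)^{(1)}_\fm$ is $\sH^{(1)}$ for $i=d$, and zero otherwise. Now localize the sequence of Lemma \ref{van}(2). Its first term becomes torsion, because $\pm p^{-1}\not\equiv1$, so it maps to zero in the free module $\sH$. This proves (1).

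Dually, $a^*$ identifies $\sH_\Lambda^{(1/p)}$ with $\Lambda[Z_\Pa]^{w=-1}_\fm/\Theta\Lambda[Z_\hs]_\fm$, and $\Theta$ is injective on $\Lambda[Z_\hs]_\fm$. In particular $F=p^{-1}$ on $\sH_\Lambda^{(1/p)}$. Therefore
\[\rH^1_{\mathrm{sing}}(\QQ_p,\sH_\Lambda)\cong\sH_\Lambda^{(1/p)}/\mathrm N\sH_\Lambda^{(1)}\cong\Lambda[Z_\Pa]_\fm^{w=-1}/(\ker\theta^\vee+\operatorname{im}\Theta)\cong\Lambda[Z_\hs]_\fm/\theta^\vee\Theta,\]
and Lemma \ref{gram} gives (2). In the same way, $a$ identifies the kernel of $\mathrm N$ on $\sH_\Lambda^{(1)}$ with $\Theta(\Lambda[Z_\hs]_\fm[P_p(1)])$. In (3), the module $\sH_\Lambda[I]$ is unramified by Lemma \ref{typic}(2), and $P_p(1)\in I$. We conclude by \eqref{morita}.
\end{proof}

\subsection{The good reduction case}
In case (G), the sequence \eqref{les} becomes
\begin{equation}\label{ext}
0\to\rH^{d-1}(X^\sss)_\fm\to\rH^d_c(U)_\fm\to\sH_\Lambda\to0.
\end{equation}
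The first term is $\Lambda[Z_\Pa]_\fm$, on which $F=w/p$. If $p$ is a level raising prime, then $w=1$ on it, by \eqref{factor}. The snake lemma for $1-pF$ gives a map
\[\partial:\sH_\Lambda^{F=1/p}\to\Lambda[Z_\Pa]_\fm.\]
The Abel--Jacobi map is the connecting map of the Poincar\'e dual of \eqref{ext}, so it is dual to $\partial$. Thus Theorem \ref{A}(1) follows from the case $\Lambda=k$ of the next theorem.

\begin{theorem}\label{good}
In case (G), let $p$ be a level raising prime and let $\Lambda$ be finite. Put $\sH_\Pa=\rH^d(X_\Pa)_\fm$.
\begin{enumerate}
\item (Ihara's lemma.) The map $\Theta:\sH_\Lambda\to\sH_\Pa$ is injective.
\item The map $\partial$ is injective.
\item If $p$ is level raising for $(\chi,T)$, then $\partial$ induces an isomorphism $\Hom_{G_\QQ}(T,\sH_\Lambda[I])\cong\Lambda[Z_\Pa][I]$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The kernel is stable under $G_\QQ$. If it is non-zero, Proposition \ref{vanish} shows that it contains a non-zero $\xi\in\sH_\Lambda^{(1)}$. Lift $\xi$ to $\tilde\xi\in\rH_c^d(U)^{(1)}_\fm$. The operator $1-pF$ is invertible on $\sH_\Pa^{(1)}$, so by Proposition \ref{key} the class $\Theta_2\tilde\xi$ maps to zero in $\sH_\Pa$. For any $\zeta\in\sH_\Lambda$, with lift $\tilde\zeta$, we obtain
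\[0=\langle\Theta_2\tilde\xi,\Theta_2\tilde\zeta\rangle=\langle Q\tilde\xi,\tilde\zeta\rangle=\langle Q\xi,\zeta\rangle.\]
The pairing on $\sH_\Lambda$ is perfect, and $Q$ is invertible on $\sH_\Lambda^{(1)}$. Hence $\xi=0$, a contradiction.

(2) If $\partial\xi=0$, then $\xi$ has a lift killed by $1-pF$. Proposition \ref{key} gives $\Theta\xi=0$, so $\xi=0$.

(3) By Lemma \ref{gram} and Proposition \ref{key}, the map
\[(\Theta^+,\Theta^-):(\rH^i_c(U)_\fm^{(1)})^{\oplus2}\to\rH_c^i(U_\Pa)^{(1)}_\fm\]
is an isomorphism for all $i$, and $\sH_\Pa^{w=1}=\Theta^+\sH_\Lambda$. We have $\rH_c^{2n}(U)_\fm=\rH^{2n}_c(X)_\fm=0$. So \eqref{les} for $X_\Pa$ gives an exact sequence
\[(\sH_\Lambda^{(1)})^{\oplus2}\xrightarrow{(\Theta^+,\Theta^-)}\sH_\Pa^{(1)}\xrightarrow{a}\Phi_\fm^{(1)}\to0.\]
The eigenvalue $-1$ occurs neither in $\sH_\Pa$ nor in $\rH_c^{2n}(U_\Pa)_\fm$, by Propositions \ref{vanish} and \ref{ES}. Hence $\Phi_\fm^{(1)}=\Phi_\fm=\Lambda[Z_\Pa]_\fm$.

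Put $\sH^-=\sH_\Pa^{w=-1}$. By duality, $a^*$ embeds $\Lambda[Z_\Pa]_\fm$ in $(\sH^-)^{(1/p)}$. The kernel of $\mathrm N$ on $(\sH^-)^{(1)}$ is therefore the kernel of $a$, which is $\Theta\sH_\Lambda^{(1)}$. By Lemma \ref{typic}(2), the module $\sH^-[I]$ is unramified at $p$. Using \eqref{morita} and (1), we find
\[\len\Lambda[Z_\Pa][I]\leq\len\sH^-[I]^{(1/p)}=\len\sH^-[I]^{(1)}\leq\len\sH_\Lambda[I]^{(1)}=\len\sH_\Lambda[I]^{(1/p)}.\]
On the last module $F=p^{-1}$, and $\partial$ embeds it in the first. So this embedding is onto.
\end{proof}

For the use of the singular points of $X_\Pa$ in Mazur's principle when $n=2$, see \cite{vH}.

\section{Reciprocity laws}
\subsection{The diagonal class}
We return to the setting of Theorem \ref{B}. For $|S|$ odd, put $\sH=\rH^d(X_S,\cO(n))_\fm$ and $\sH'=\rH^{d-1}(Y_S,\cO(n-1))_{\fm'}$.

\begin{definition}\label{pair}
A \emph{pair of eigenforms of level $S$} consists of eigensystems $(\chi,T)$ and $(\chi',T')$ over $\cO$ lifting $\rb$ and $\rb'$, with kernels $I$ and $I'$, and of elements
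\[
\begin{cases}
\varphi\in\cO[Z_S][I],\quad\varphi'\in\cO[Z_S^\flat][I']&\text{if $|S|$ is even},\\
\varphi\in\Hom_{G_\QQ}(T,\sH[I]),\quad\varphi'\in\Hom_{G_\QQ}(\sH'/I',T')&\text{if $|S|$ is odd},
\end{cases}
\]
that are non-zero modulo $\lambda$. We include in the data the usual properties given by local-global compatibility.
\begin{itemize}
\item $T$ is symplectic with cyclotomic multiplier. $T'$ is orthogonal and unramified outside $\Sigma$.
\item At every $v\notin\Sigma\cup S$, both are unramified and match the Hecke polynomials.
\item At $\ell$, both are crystalline, with Hodge--Tate weights in the ranges of $\sH$ and $\sH'$ respectively.
\item At $p\in S$, $T$ is the sum of an unramified representation and a ramified extension of $\cO$ by $\cO(1)$.
\end{itemize}
\end{definition}

Fix such a pair, of level $S_0$. Let $\Lambda=\cO/\lambda^m$, and reduce everything modulo $\lambda^m$. Call an admissible prime $p\notin S_0$ \emph{$m$-admissible} if it is level raising for $(\chi,T_\Lambda)$. We consider the sets $S$ obtained by adding $m$-admissible primes to $S_0$. When $m=1$ we allow all finite sets of admissible primes, and call every admissible prime $1$-admissible. We write $Sp$ for $S\cup\{p\}$.

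Let $M_S$ and $M'_S$ be the modules displayed in Definition \ref{pair}, with coefficients in $\Lambda$. Define $\Sel_S\subset\rH^1(\QQ,\bT_\Lambda)$ by the following local conditions. At $v\notin S$ take the image of $\rH^1_f(\QQ_v,\bT)$. At $p\in S$ take the \emph{ordinary} condition, the image of $\rH^1(\QQ_p,\Lambda(1))$ under $\Lambda(1)=T_\Lambda^{(1/p)}\otimes T_\Lambda'^{(1)}\subset\bT_\Lambda$. When $m=1$ and $p\in S_0\smallsetminus S$, take instead the unramified condition.

At $p\in S_0$ the ordinary condition is the image of $\rH^1(\QQ_p,\bT)=\rH^1_f(\QQ_p,\bT)$, because the extension is ramified. Since $\rb\otimes\rb'$ is irreducible (see Lemma \ref{cheb}), it follows that $\Sel_{S_0}=\Sel[\lambda^m]$.

\begin{construction}
Let $|S|$ be odd. By Proposition \ref{vanish}, the class of the graph of $\iota$, localized at $(\fm,\fm')$, lies in
\[\rH^1(\QQ,\sH\otimes\sH')=\Ext^1(\sH,\sH'(1)).\]
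It is the component $\sH[-d]\to\sH'(1)[1-d]$ of $\iota^*:\RG(X_S,\cO(n))\to\RG(Y_S,\cO(n))$. For $(j,j')\in M_S\times M'_S$, pull-back and push-out give $\kappa(j,j')\in\Ext^1(T_\Lambda,T'_\Lambda(1))=\rH^1(\QQ,\bT_\Lambda)$. The class $\kappa(\varphi,\varphi')$ is defined in the same way over $\cO$.
\end{construction}

The map $\iota$ extends to integral models $\cY\to\cX$ at every $p\notin\Sigma$.

\begin{lemma}\label{inter}
Let $|S|$ be odd and let $p$ be admissible. Consider the component of $Y^\sss$ indexed by a lattice $L^\flat$, and put $L=L^\flat\oplus\ZZ_px$.
\begin{enumerate}
\item If $p\notin S$, this component maps isomorphically to the component of $X^\sss$ indexed by $L$.
\item If $p\in S$, then $\cY$ avoids the singular points of $\cX$. In the Rapoport--Zink space, the given component lies on $S_L$ and on no other component, and $\overline Y$ meets $S_L$ along it with multiplicity one.
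\end{enumerate}
\end{lemma}
\begin{proof}
In the Rapoport--Zink space of a self-dual lattice, let $\mathcal Z(A)$ be the locus where a lattice $A$ of special quasi-endomorphisms is integral. For a vertex lattice $A$ it is the reduced Bruhat--Tits stratum \cite{HP,LZ}. In (1), the space of $Y$ is $\mathcal Z(x)$, and both components are given by $\mathcal Z(L)$.

In (2), every geometric point of the special fibre of the smooth scheme $\cY$ lifts to a point over the Witt vectors. Such a point of the regular scheme $\cX$ lies in its smooth locus. Now multiply the form by $p$. Embed $\ZZ_px$ primitively in a self-dual plane $H$, with orthogonal complement $\ZZ_px'$. In the Rapoport--Zink space of rank $2n+2$, the spaces of $X$ and $Y$ are $\mathcal Z(x')$ and $\mathcal Z(H)$, and the components of $X^\sss$ are given by the $\mathcal Z(L_1\oplus\ZZ_px')$. Their intersections with $\mathcal Z(H)$ are the $\mathcal Z(L_1+H)$. Such an intersection contains $\mathcal Z(L^\flat\oplus H)$ if and only if $L_1\subset L^\flat\oplus H$, that is, $L_1=L$. It then equals $\mathcal Z(L^\flat\oplus H)$, which is reduced of the expected dimension $n-1$.
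\end{proof}

\begin{lemma}
The class $\kappa(j,j')$ lies in $\Sel_S$.
\end{lemma}
\begin{proof}
Outside $\Sigma\cup S$ the class is unramified, by good reduction. At $v\in\Sigma\smallsetminus\{\ell\}$ the local $\rH^1$ vanishes, by Assumption \ref{hyp}, duality and the Euler characteristic formula.

At $\ell$, both varieties have smooth models with good compactifications \cite{MP19}. So $\sH[1/\ell]$ and $\sH'[1/\ell]$ are crystalline, and pure because they are interior. The class of the graph lies rationally in $\rH^1_g$ \cite[Theorem B]{NN}, which equals $\rH^1_f$ by purity. Hence $\kappa(j,j')$ is an extension of Fontaine--Laffaille modules. Such an extension lifts to $\rH^1_f(\QQ_\ell,\bT)$ \cite[Lemmas 4.4 and 4.5]{BK}.

Let $p\in S$. By Lemma \ref{inter}(2), the composite $\Phi^*[-d]\to\RG(X_S)\to\RG(Y_S)(1)$ is zero in the derived category of $G_{\QQ_p}$-modules. By the dual of Theorem \ref{ram}(1), the restriction of $j$ to the line $T_\Lambda^{(1/p)}$ factors through $\Phi^*$. So $\kappa(j,j')$ splits over that line, and comes from $(T_\Lambda^{(1/p)})^\perp\otimes T'_\Lambda$. By admissibility, the only part of this module with non-zero cohomology is $T_\Lambda^{(1/p)}\otimes T_\Lambda'^{(1)}$.
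\end{proof}

\subsection{The two laws}
Let $z_S$ be the bilinear map on $M_S\times M'_S$ given by $\cP$ for even $|S|$, and by $\kappa$ for odd $|S|$. At an $m$-admissible prime $p$, the group $\rH^1(\QQ_p,\bT_\Lambda)$ is the direct sum of its unramified and ordinary parts. Each is free of rank one over $\Lambda$.

\begin{theorem}\label{rec}
Let $p\notin S$ be $m$-admissible. There are isomorphisms $M_S\cong M_{Sp}$ and $M'_S\cong M'_{Sp}$ such that, for suitable generators of the two lines,
\[\loc_pz_{Sp}=z_S\quad\text{if $|S|$ is even},\qquad\loc_pz_S=z_{Sp}\quad\text{if $|S|$ is odd}.\]
\end{theorem}
\begin{proof}
In both cases $Y$ is of type (E) at $p$. Identify $T_\Lambda'^{(1)}$ with $\Lambda$. By Lemma \ref{typic}(2), giving $j'$ amounts to giving a linear form on $\sH_\Lambda'^{(1)}/I'$.

Suppose that $|S|$ is even, and take $X=X_{Sp}$. Match $j$ with $f$ by Theorem \ref{ram}(3). Match $j'$ with its composite $f'$ with the cycle class map, which is an isomorphism by Proposition \ref{tate}. The ordinary line maps isomorphically to $\rH^1_{\mathrm{sing}}=\Hom(T_\Lambda^{(1)},T_\Lambda'^{(1)})$.

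The class $j(v_1)$ is fixed by inertia. By Proposition \ref{vanish}, it has a unique lift $\xi$ to $\rH^d(X_{\QQ_p^{\mathrm{ur}}})$ localized at $\fm$ away from $p$. Up to sign,
\[\loc_p\kappa(j,j')=j'(\res\iota^*\xi)=j'(\iota^*\res\xi).\]
Here $\res\xi\in\rH^{d-1}(X^\square,\Lambda(n-1))$ is the residue along the smooth locus $X^\square$ of the special fibre. We claim that, up to a unit independent of $j$,
\begin{equation}\label{residue}
\res\xi=\sum_{L}f(L)[S_L],
\end{equation}
where the sum runs over all components of $X^\sss$.

The boundary map $b:\rH^{d-1}(X^\square,\Lambda(n-1))\to\Phi^*(-1)=\Phi$ is injective after localization, since $\rH^{d-1}(X)$ then vanishes. By the dual of Lemma \ref{van}(2), it sends the right side of \eqref{residue} to $\pm\Theta f=\pm a(j(v_1))$. To compute $b(\res\xi)$, let $A$ be the strict local ring at a singular point $\sigma$, and let $D$ be the punctured spectrum of $A/p$. Consider the maps
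\[\mathrm R^d\Psi_\sigma\leftarrow\rH^d(A[1/p],\Lambda(n))\xrightarrow{\res}\rH^{d-1}(D,\Lambda(n-1))\xrightarrow{b}\rH^d_\sigma(\overline X,\RP)(-1).\]
The first is an isomorphism by the Hochschild--Serre spectral sequence. The second is an isomorphism because, by absolute purity, the punctured spectrum of $A$ has cohomology only in degrees $0$ and $4n-1$. The third is an isomorphism because $\rH^d_\sigma(\overline X,\RP)\to\mathrm R^d\Psi_\sigma$ is zero for odd $d$. All the rings $A$ are isomorphic. So $b(\res\xi)$ is a fixed unit times $a(j(v_1))$, which proves \eqref{residue}. Lemma \ref{inter}(2) now gives $j'(\iota^*\res\xi)=\sum_zf(\iota z)f'(z)$, up to that unit.

Suppose next that $|S|$ is odd, and take $X=X_S$. Let $v_2$ generate $T_\Lambda^{(1/p)}$. Match $j$ with $f=\partial j(v_2)$, by Theorem \ref{good}(3). By Proposition \ref{tate}, the form $j'$ is restriction to $Y^\sss$ followed by pairing with a unique $f'\in M'_{Sp}$. The unramified class $\loc_p\kappa(j,j')$ is determined by its value on $v_2$, projected to $T_\Lambda'^{(1)}(1)$. The composite
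\[\RG(\overline X)\to\RG(\overline Y)(1)\to\rH^{d-1}(Y^\sss)(1)[1-d]\]
factors through $\RG(\overline X)\to\rH^{d-1}(X^\sss)[1-d]$, whose localization is the class of the extension \eqref{ext}. The value in question is therefore the pairing of $f'$ with $\iota^*\partial j(v_2)$, up to a fixed unit. By Lemma \ref{inter}(1), this is $\cP(f,f')$.
\end{proof}

\section{Application to Selmer groups}
The arguments of this section follow Howard \cite{How}, who treats representations of rank two. Write $\overline{\Sel}_S$ for the group $\Sel_S$ with $m=1$. Our local conditions give $\Sel_S[\lambda]=\overline{\Sel}_S$.

\subsection{Changing one prime}
\begin{lemma}\label{cheb}
Every cyclic submodule of $\rH^1(\QQ,\bT_\Lambda)$ injects into $\rH^1(\QQ_p,\bT_\Lambda)$ for infinitely many $m$-admissible $p$.
\end{lemma}
\begin{proof}
The groups $\Gamma_0$ of $\rb$ and $\rb'$ are perfect, contain the commutator subgroups of the images, and have no common simple quotient. So the joint image contains their product. In particular $\rb\otimes\rb'$ is irreducible.

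Let $L$ be the field cut out by $T_\Lambda$ and $T'_\Lambda$. The group $\mathrm{Gal}(L/\QQ)$ contains the central element $(-1,1)$, so a non-zero class $s\in\rH^1(\QQ,\rb\otimes\rb')$ stays non-zero over $L$. Then $s(G_L)$ spans $\rb\otimes\rb'$. Let $g\in G_\QQ$ lift the prime-to-$\ell$ part of the Frobenius of an admissible prime in $\mathrm{Gal}(L/\QQ)$. It has the exact eigenvalue $1$ on $T_\Lambda$. Choose $h\in G_L$ with $s(hg)\notin(g-1)(\rb\otimes\rb')$. Primes with Frobenius close to $hg$ are $m$-admissible and satisfy $\loc_ps\neq0$. Apply this to the socle of the given submodule.
\end{proof}

\begin{lemma}\label{dual}
Let $p\notin S$ be $m$-admissible. The maps $\loc_p$ on $\Sel_S$ and on $\Sel_{Sp}$ have the same kernel, and the lengths of their images add up to $m$.
\end{lemma}
\begin{proof}
The local conditions are self-dual. By Poitou--Tate duality, the Selmer group with no condition at $p$ has as image an isotropic submodule $J$ of length $m$ in the hyperbolic plane $\Lambda\oplus\Lambda$. Let $\lambda^a\Lambda$ and $\lambda^b\Lambda$ be its projections. Some element of $J$ generates both projections, and it is isotropic, so $a+b\geq m$. Comparing lengths gives $J=\lambda^a\Lambda\oplus\lambda^{m-a}\Lambda$.
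\end{proof}

\begin{proposition}\label{descent}
Let $|S|$ be even and let $(f,f')\in M_S\times M'_S$. Suppose that $\Sel_S$ has length $s$ and exponent $\lambda^a$.
\begin{enumerate}
\item We have $z_S(f,f')\in\lambda^a\Lambda$.
\item If $2s\leq m$, there is an $S'\supset S$ of even cardinality with $\Sel_{S'}=0$ and
\[z_S(f,f')\equiv u\,\lambda^{s/2}z_{S'}(f,f')\pmod{\lambda^{m-s}},\qquad u\in\Lambda^\times.\]
Here $(f,f')$ is transported by the isomorphisms of Theorem \ref{rec}.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume $s>0$. Choose $p$ such that $\loc_p$ is injective on a cyclic submodule of $\Sel_S$ of length $a$. By Lemma \ref{dual}, $\loc_p\Sel_{Sp}=\lambda^a\Lambda$. Theorem \ref{rec} gives (1).

Write $\Sel_{Sp}=\Lambda g+A$, where $A$ is the kernel of $\loc_p$. Then $\lambda^aA=0$, and $\Lambda g$ has length $m-b$ with $0\leq b\leq a$. Choose $q$ such that $\loc_q$ is injective on $\Lambda g$. Since $m-b\geq a$, we have $\loc_q\Sel_{Sp}=\lambda^b\Lambda$. Two applications of Lemma \ref{dual} give
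\[\len\Sel_{Spq}=s-2(a-b).\]
Write $z_{Sp}(f,f')\in cg+A$. By Theorem \ref{rec}, modulo $\lambda^{m-a}$ the values of $z_S$ and $z_{Spq}$ are unit multiples of $c\lambda^a$ and $c\lambda^b$. Lemma \ref{dual} with $m=1$ shows that $\dim\overline{\Sel}$ drops by one at each of the two steps. Induction on this dimension proves (2).
\end{proof}

\begin{proposition}\label{prim}
Let $m=1$ and suppose that $(\rb,\rb')$ is primitive. Then all the $M_S$ and $M'_S$ are lines, and $z_S\neq0$ whenever $\dim\overline{\Sel}_S\leq1$.
\end{proposition}
\begin{proof}
The first claim follows from Theorem \ref{rec}. Call $S$ a \emph{core} set if $\dim\overline{\Sel}_S\leq1$. The set in the definition of primitivity has zero Selmer group, by Proposition \ref{descent}(1). Lemma \ref{dual} then gives $\dim\overline{\Sel}_S\equiv|S|\pmod2$ for all $S$.

Suppose that $S$ and $Sp$ are both core. Then $\loc_p$ is injective on the Selmer group of the one of odd cardinality. By Theorem \ref{rec}, $z_S\neq0$ if and only if $z_{Sp}\neq0$. It remains to join any two core sets by such steps.

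By Lemmas \ref{cheb} and \ref{dual}, any finite set lies in a core set. So consider core sets $S\subset S'$, and argue by induction on $|S'\smallsetminus S|$. We are done if $S'\smallsetminus\{q\}$ is core for some $q\in S'\smallsetminus S$. Otherwise $\overline{\Sel}_{S'}$ is a line killed by all these $\loc_q$, and so it equals $\overline{\Sel}_S$. Choose $p\notin S'$ at which this line localizes non-trivially. Then $Sp$ and $S'p$ have zero Selmer group, and $S'p\smallsetminus\{q\}$ is core. The induction hypothesis applies to $Sp\subset S'p\smallsetminus\{q\}$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
Put $S=S_0$, and suppose first that $|S|$ is even. If $\Sel$ is infinite, Proposition \ref{descent}(1) shows that $\cP(\varphi,\varphi')$ vanishes modulo every $\lambda^m$. If $\Sel$ has finite length $s$, Proposition \ref{descent}(2) with $m$ large shows that $\lambda^{s/2}$ divides $\cP(\varphi,\varphi')$. This proves (1).

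The forms $\varphi,\varphi'$ generate free $\Lambda$-submodules of $M_S,M'_S$. So their transports to $S'$ are functions that are non-zero modulo $\lambda$. In the primitive case, Proposition \ref{prim} shows that their period is a unit. Thus finiteness of $\Sel$ implies $\ord_\lambda\cP(\varphi,\varphi')=s/2$.

Now let $|S|$ be odd. The module $\rH^1_f(\QQ,\bT)$ is free, of rank equal to the corank of $\Sel$. Suppose that $\kappa(\varphi,\varphi')\neq0$ or that the corank is one. In either case $\kappa(\varphi,\varphi')=cg$, with $c\in\cO$ and $g$ not divisible by $\lambda$. For each $m$, choose an $m$-admissible $p$ such that $\loc_pg$ generates the unramified line. By Theorem \ref{rec} and Lemma \ref{dual}, the value $z_{Sp}(\varphi,\varphi')$ is a unit multiple of $c$, and
\begin{equation}\label{last}
\len\Sel_{Sp}=\len\Sel[\lambda^m]-m.
\end{equation}

If $c\neq0$ and $m>\ord_\lambda c$, then $c$ kills $\Sel_{Sp}$, by Proposition \ref{descent}(1). This group has at most $\dim\overline{\Sel}_S$ generators. So \eqref{last} is bounded as $m$ grows, and the corank is one.

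Whenever the corank is one, \eqref{last} equals $s=\len(\Sel/\Sel_{\mathrm{div}})$ for large $m$. Proposition \ref{descent}(2), applied to $Sp$, gives $\ord_\lambda c\geq s/2$. This proves (2). In the primitive case Proposition \ref{prim} gives equality, and in particular $c\neq0$. This completes the proof of (3).\qed

\end{document}
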